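\documentclass{amsart}
\usepackage{amssymb}

\begin{document}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[An upper bound of stick number]%
{The stick number of a knot is at most its crossing number plus three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The stick number of a knot is the least number of straight segments from which it can be built. We prove that it is at most $c+3$, where $c$ is the crossing number. The best general bound known before was $\frac32(c+1)$. As a consequence the ratio of stick number to crossing number is asymptotically at most one, as conjectured by Cantarella, Rechnitzer, Schumacher and Shonkwiler. For non-split links with $\mu$ components we obtain the bound $c+\mu+2$, which is attained for every $\mu$.
\end{abstract}

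\maketitle

\section{Polygonal links and Stick number}
The comparison of the \emph{stick number\/} of a knot with its crossing number goes back to Negami~\cite{N1991}. A \emph{polygonal link\/} is a link in $\mathbb R^3$ made of finitely many straight segments. The segments are called \emph{sticks\/} and their endpoints are called \emph{joints}. The stick number $s(L)$ is the least number of sticks, or equivalently of joints, in a polygonal link isotopic to $L$. We write $c(L)$ for the minimal crossing number and $\mu(L)$ for the number of components.

\begin{theorem}[Negami 1991]
If $K$ is a nontrivial knot, then $s(K)\le 2c(K)$.
\end{theorem}

Few stick numbers are known exactly. Those of the smallest knots are found in~\cite{R1994,Cal2001}, and those of certain torus knots and their sums in~\cite{ABGW1997,J1997}. In~\cite{CRSS2025}, Cantarella, Rechnitzer, Schumacher and Shonkwiler computed upper bounds for all prime knots up to thirteen crossings. Table~\ref{tab:small} shows the largest of their bounds for each crossing number. The entries up to seven crossings are exact.

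\begin{table}[htb]\small
\renewcommand\arraystretch{1.2}
\centering
\caption{Stick numbers of prime knots up to 13 crossings}\label{tab:small}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|c|c|}
\hline
$c(K)$ & 3&4&5&6&7&8&9&10&11&12&13\\ \hline
$s(K)\le$ & 6&7&8&8&9&10&10&11&12&12&13\\ \hline
\end{tabular}
\end{table}

\section{Stick number and crossing number}
The best general upper bound so far comes from the arc index $\alpha(K)$. Bae and Park proved $\alpha(K)\le c(K)+2$~\cite{BP2000}, and Jin and Park proved $\alpha(K)\le c(K)$ for non-alternating prime knots~\cite{JP2010}. In~\cite{HO2011}, Huh and Oh converted arc presentations into polygons.

\begin{theorem}[Huh-Oh]\label{thm:HO}
If $K$ is a nontrivial knot, then $s(K)\le\frac32(\alpha(K)-1)$. Hence $s(K)\le\frac32(c(K)+1)$.
\end{theorem}

Bounds with leading coefficient one were known for special families. McCabe proved $s(K)\le c(K)+3$ for 2-bridge knots~\cite{M1998}, and Huh, No and Oh lowered this to $c(K)+2$ when $c(K)\ge6$~\cite{HNO2011}. Lee, No and Oh obtained the bound $c(K)+3$ for a class of Montesinos knots~\cite{LNO2021}. The best asymptotic coefficient over all knots is
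$$\beta_*=\limsup_{c(K)\to\infty}\frac{s(K)}{c(K)}.$$
The authors of~\cite{CRSS2025} showed that $\frac23\le\beta_*\le\frac32$, the upper bound being Theorem~\ref{thm:HO}, and conjectured that $\beta_*\le1$. Our result proves this conjecture.

\begin{theorem}\label{thm:main}
If $L$ is a non-split link, then $s(L)\le c(L)+\mu(L)+2$. In particular, every knot $K$ satisfies
$$s(K)\le c(K)+3.$$
\end{theorem}

\begin{corollary}
$\beta_*\le1$.
\end{corollary}

The superbridge index of a knot is at most half of its stick number~\cite{J1997}, so we also have the following.

\begin{corollary}
The superbridge index of a knot $K$ is at most $\frac12(c(K)+3)$.
\end{corollary}

Equality holds in Theorem~\ref{thm:main} for the knots with at most five crossings. It also holds for the open chain of $\mu$ rings, which has a diagram with $2\mu-2$ crossings and needs three sticks for each ring. Thus the term $\mu(L)$ cannot be removed. We do not determine the value of $\beta_*$ in $[\frac23,1]$, nor whether the inequality $s(K)\le c(K)$, seen in the last two columns of Table~\ref{tab:small}, persists for larger knots.

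Our count of one joint for each crossing is suggested by the contraction method for the arc index. There a diagram is contracted into a distinguished vertex $v_0$ at the cost of one arc for each crossing~\cite{BP2000}. Jin and Park showed that when a desired step is obstructed, the obstruction is enclosed by a simple closed curve, and the enclosed part can be contracted first without losing primeness or changing the count~\cite[Proposition~8]{JP2010}. Our proof has a similar step, with joints in place of arcs and without passing through an arc presentation. We try to draw a diagram with one joint at each crossing. The obstructions turn out to be the curves which meet the diagram in four points, so contracting them leads to Conway's sums and basic polyhedra~\cite{Con1970}. We then show that each contracted part can be restored with one joint for each of its crossings and closed components.

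Two other ideas are borrowed. The contracted diagram is straightened by Tutte's barycentric method~\cite{T1963}, which was adapted to prescribed straight angles by de~Fraysseix and Ossona de Mendez~\cite{FO2007} and by Aerts and Felsner~\cite{AF2017}. We need a version with rays of prescribed directions and prove it below. The plane figure is lifted to space by means of Whiteley's correspondence between woven lines and bar frameworks~\cite{W1989}.

\section{Tangles and their drawings}
For a set $W$ of vertices of a graph, let $\partial W$ be the set of edges with exactly one endpoint in $W$. In a 4-valent graph $|\partial W|$ is even. A connected 4-valent graph on the sphere is \emph{prime\/} if it has at least two vertices and $|\partial W|\ge4$ for every nonempty proper set $W$ of vertices. A link diagram is prime if it is such a graph.

A \emph{tangle\/} $T$ is a diagram in a disk consisting of two strings and $m(T)\ge0$ closed components. Its number of crossings is $c(T)$. Its four \emph{ends\/} are numbered $1,2,3,4$ counterclockwise, starting at the upper right, and \emph{side $i$\/} lies between the ends $i$ and $i+1$, with indices modulo 4. Thus side 2 is the left side and side 4 is the right side. Two tangles are \emph{equivalent\/} if they represent tangles in the ball which are isotopic with the boundary fixed. The sum $T_1+T_2$ is formed by joining the right ends of $T_1$ to the left ends of $T_2$. We write $X$ for a single crossing of either sign, and call $X+\cdots+X$ a \emph{row}.

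Collapsing the outside of the disk to a vertex $v_0$ gives a 4-valent graph $G(T)$ on the sphere. The edges at $v_0$ are also called ends. We say that $T$ is \emph{prime\/} if $G(T)$ is prime. A prime tangle is \emph{basic\/} if $c(T)\ge3$ and $|\partial W|\ge6$ for every set $W$ of crossings with $2\le|W|<c(T)$.

\begin{lemma}\label{lem:contract}
Let $T$ be a prime tangle with $c(T)\ge2$. Then either $T$ is, after a rotation, a sum of two prime tangles, or $T$ is obtained from a basic tangle by replacing each crossing with a prime tangle.
\end{lemma}

\begin{proof}
Suppose that $W$ is a set of crossings with $2\le|W|<c(T)$ and $|\partial W|=4$. By primeness, $W$ and its complement in $G(T)$ span connected subgraphs. Hence they are separated by a simple closed curve meeting $G(T)$ in four points. Contracting either side of this curve to a vertex gives a prime graph, since every edge cut of the contracted graph is an edge cut of $G(T)$. So the curve encloses a prime tangle, and contracting it to a crossing leaves a prime tangle with at least two crossings.

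We repeat this as long as possible. If three or more crossings remain, the result is basic. If two remain, any two of the three vertices are joined by two edges. These edges are adjacent at both endpoints, because all other edges lie on the same side of them as the third vertex. So the result is a rotation of $X+X$.
\end{proof}

A \emph{figure\/} is a finite union of closed polygons and polygonal lines in the plane, where each polygonal line has at least one joint and begins and ends with a ray. Both segments and rays are called sticks. All multiple points are required to be transverse double points away from the joints. For a set $S$ of sticks, let $j(S)$ be the number of joints which are endpoints of at least one stick of $S$, and let $x(S)$ be the number of crossings between two sticks of $S$. We put
$$\delta(S)=j(S)-x(S).$$
Let $k(S)$ be the number of rays in $S$, and let $\Delta(S)$ be the set of their directions.

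\begin{lemma}\label{lem:lift}
Let $P$ be a figure without parallel rays such that $\delta(S)+k(S)\ge3$ whenever $|S|\ge2$. Choose an overstrand at each crossing. Then an arbitrarily small perturbation of $P$ has a lift to $\mathbb R^3$ which is straight over each stick and has the chosen overstrands.
\end{lemma}

\begin{proof}
We use the theorem of Pollaczek-Geiringer and Laman~\cite{PG1927,L1970} in the following form. Suppose that in a graph every set $S$ of at least two vertices spans at most $2|S|-3$ edges. Then, for an open dense set of placements $(P_s)$ of its vertices in $\mathbb R^2$, the linear forms $\langle P_s-P_t,V_s-V_t\rangle$ in the variables $V_s\in\mathbb R^2$, one for each edge $st$, are linearly independent.

We may assume that each stick $s$ lies on a line $y=a_sx+b_s$ and that the slopes are distinct. Take the sticks as the vertices of a graph, with an edge for each joint and each crossing. The sticks of $S$ have $2|S|-k(S)$ endpoints counted with multiplicity, so $2|S|-k(S)-j(S)$ joints are shared by two of them. Hence $S$ spans $2|S|-k(S)-\delta(S)\le2|S|-3$ edges. After a small move of the lines, the forms are independent for $P_s=(a_s,b_s)$.

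Give the stick $s$ the height function $z=A_sx+B_s$ and put $V_s=(B_s,-A_s)$. At the common point of $s$ and $t$ the difference of their heights is
$$(B_s-B_t)-(A_s-A_t)\frac{b_s-b_t}{a_s-a_t}=\frac{\langle P_s-P_t,V_s-V_t\rangle}{a_s-a_t}.$$
By independence we can make this difference $0$ at every joint and $1$ or $-1$, as required, at every crossing.
\end{proof}

A \emph{frame\/} is a quadruple $\mathbf u=(u_1,u_2,u_3,u_4)$ of unit vectors in the plane with the following properties.
\begin{enumerate}
\item The counterclockwise angles $\theta_i$ from $u_i$ to $u_{i+1}$ satisfy $0\le\theta_i<\pi$ and have sum $2\pi$.
\item No two of the vectors are opposite.
\end{enumerate}
At most one $\theta_i$ is zero. Exactly one of $\theta_1+\theta_2$ and $\theta_3+\theta_4$ is less than $\pi$, and if it is the latter, then $\theta_1$, $\theta_2$ and $\theta_3+\theta_4$ are positive. For a subset $\Delta$ of $\{u_1,u_2,u_3,u_4\}$ we define
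$$
f(\Delta)=\begin{cases}
3&\text{if $\Delta$ is empty,}\\
2&\text{if $|\Delta|=1$,}\\
1&\text{if $|\Delta|\ge2$ and $\Delta$ lies in an open half plane,}\\
0&\text{otherwise.}
\end{cases}
$$
Half planes of directions are always bounded by a line through the origin. The whole frame has $f=0$, and by (2) every set with $f=0$ has at least three elements. Adding a direction does not increase $f$, and removing one increases it by at most one.

A \emph{drawing\/} of $T$ with frame $\mathbf u$ is a figure with four rays and with crossing information, such that its part in a large disk is equivalent to $T$ and the ray at the end $i$ has direction $u_i$. Small changes of the joints and directions do not change the diagram, provided that rays of equal direction keep equal directions. A drawing is \emph{sparse\/} if
\begin{equation}\label{eqn:sparse}
\delta(S)\ge f(\Delta(S))\qquad\text{whenever }|S|\ge2.\tag{$\dagger$}
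\end{equation}
A single segment has $\delta=2$ and a single ray has $\delta=1$. Hence every nonempty set $S$ of sticks of a sparse drawing satisfies
\begin{equation}\label{eqn:half}
\delta(S)\ge0,\quad\text{and}\quad\delta(S)\ge1\text{ if $\Delta(S)$ lies in an open half plane.}\tag{$\ddagger$}
\end{equation}

The next two lemmas build sparse drawings from smaller ones. They are illustrated in Figure~\ref{fig:ops}.

\begin{figure}[htb]
\centering\small
\setlength{\unitlength}{0.9pt}
\begin{picture}(100,80)
\put(50,30){\circle*{3}}\put(50,50){\circle*{3}}
\put(50,30){\line(1,1){40}}\put(50,30){\line(-1,1){40}}
\put(50,50){\line(3,-2){45}}\put(50,50){\line(-3,-2){45}}
\put(88,73){$u_1$}\put(2,73){$u_2$}\put(0,11){$u_3$}\put(90,11){$u_4$}
\end{picture}
\quad
\begin{picture}(110,80)
\put(30,35){\circle{24}}\put(26,32){$T$}
\put(23,45){\line(-2,3){16}}\put(21,26){\line(-1,-1){18}}
\put(37,45){\line(3,4){18}}\put(55,69){\circle*{3}}
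\put(55,69){\line(1,-2){30}}
\put(42,39){\line(3,1){60}}
\put(37,58){$a$}\put(90,59){$b$}\put(83,20){$g$}
\end{picture}
\quad
\begin{picture}(130,80)
\put(25,40){\circle{28}}\put(20,37){$T_1$}
\put(17,52){\line(-2,3){14}}\put(17,28){\line(-2,-3){14}}
\qbezier(37,47)(68.5,43.5)(100,40)\qbezier(37,33)(68.5,36.5)(100,40)
\put(100,40){\circle*{6}}\put(108,37){$T_2$}
\put(100,40){\line(1,2){16}}\put(100,40){\line(1,-2){16}}
\put(62,48){$a$}\put(62,25){$b$}
\end{picture}
\caption{Drawings of $X+X$, $T+X$ and $T_1+T_2$, without crossing information}\label{fig:ops}
\end{figure}

\begin{lemma}\label{lem:bend}
Let $\mathbf u$ be a frame with $\theta_3+\theta_4<\pi$. Turn $u_1$ counterclockwise through a sufficiently small angle to get $u_1'$, so that $\mathbf u'=(u_1',u_2,u_3,u_1)$ is a frame with positive angles. Each of the following can be done by adding one joint.
\begin{enumerate}
\item If $\theta_4>0$, a sparse drawing of $T$ with frame $\mathbf u'$ can be made into a sparse drawing of $T+X$ with frame $\mathbf u$.
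\item If $\theta_4=0$, a sparse drawing of $T$ with frame $\mathbf u'$ can be made into a sparse drawing of $T$ with frame $\mathbf u$.
\item If $\theta_4=0$, a sparse drawing of $T$ with frame $\mathbf u$ can be made into a sparse drawing of $T+X$ with frame $\mathbf u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ and $b$ be the rays at the ends 1 and 4 of the given drawing. In (1) and (2), cut $a$ at a distant point and attach there a ray $g$ of direction $u_4$. Seen from the origin, $g$ runs clockwise from approximately the direction $u_1'$ towards the direction $u_4$. It stays far from the bounded sticks and from the rays 2 and 3, even if $u_3=u_4$. It crosses $b$ once in (1) and is disjoint from $b$ in (2). In (3), turn $a$ slightly so that it crosses $b$ at a distant point, cut it just beyond this point, and attach a ray $g$ of direction $u_4$. These are drawings of the stated tangles.

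Let $S$ be a set of at least two sticks of the new drawing, and regard $S_0=S\setminus\{g\}$ as a set of sticks of the old one. If $S$ contains neither $a$ nor $g$, nothing has changed. Otherwise the new joint is counted in $j(S)$.

Suppose that no new crossing is counted in $x(S)$. Then $\delta(S)=\delta(S_0)+1$. If $|S_0|\ge2$, then (\ref{eqn:sparse}) holds because at most one direction of $\Delta(S_0)$ is missing from $\Delta(S)$. If $|S_0|=1$, it holds because $\delta(S)\ge2$ and $g\in S$.

Suppose that a new crossing is counted. Then $\delta(S)=\delta(S_0)$. In (3) we have $b\in S$, so $\Delta(S)=\Delta(S_0)$, and $a,b\in S_0$ gives (\ref{eqn:sparse}). In (1) we have $b,g\in S$, so $f(\Delta(S))\le1$, and we may assume that $\delta(S_0)=0$. Each of $\{u_1',u_1,u_2\}$ and $\{u_1',u_1,u_3\}$ lies in an open half plane. By (\ref{eqn:half}), $S_0$ contains the rays 2 and 3. Hence $S$ contains all four rays and $f(\Delta(S))=0$.
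\end{proof}

\begin{lemma}\label{lem:sum}
Let $\mathbf u$ be a frame with $\theta_2>0$. Suppose that $T_1$ has a sparse drawing with at most $n_1$ joints for every frame whose fourth angle is zero. Suppose that $T_2$ has a sparse drawing with at most $n_2$ joints for every frame whose first three angles are positive and whose fourth angle is $\theta_4$. Then $T_1+T_2$ has a sparse drawing with frame $\mathbf u$ and at most $n_1+n_2$ joints.
\end{lemma}

\begin{proof}
If $\theta_4=0$, put $u=u_1=u_4$. Then $-u$ lies strictly between $u_2$ and $u_3$. If $\theta_4>0$, choose $u$ strictly between $u_4$ and $u_1$ so that $-u$ lies strictly between $u_2$ and $u_3$. This is possible because $\theta_1,\theta_3<\pi$. We take $u$ to point to the right.

Let $P_1$ be a sparse drawing of $T_1$ with frame $(u,u_2,u_3,u)$ as in the hypothesis, and let $a$ and $b$ be its rays 1 and 4. Turn them towards each other through the same small angle, to directions $u_a$ and $u_b$. They meet at a point $O$ far to the right and at a bounded height. Cut them at $O$. The rays from $O$ with directions $u_1$ and $u_4$ meet this figure only at $O$. Indeed, they stay far from its bounded sticks, and they do not converge towards the rays 2 and 3, as $\theta_1,\theta_3\ge0$.

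Let $P_2$ be a sparse drawing of $T_2$ with frame $(u_1,-u_a,-u_b,u_4)$ as in the hypothesis. Translate it so that the lines of its rays 2 and 3 meet at $O$, and shrink it towards $O$. These lines are now the lines of $a$ and $b$. So we can merge $a$ with the ray 2 of $P_2$ into one segment, and $b$ with the ray 3 into another. We call these segments $a$ and $b$ again. The result is a drawing of $T_1+T_2$ with frame $\mathbf u$, whose joints and crossings are those of $P_1$ and $P_2$.

Let $|S|\ge2$ and $\Delta=\Delta(S)$. Let $S_i$ be the corresponding set of sticks of $P_i$, where $a$ and $b$ belong to both drawings. Write $\delta_i$ and $\Delta_i$ for $\delta(S_i)$ and $\Delta(S_i)$, computed in $P_i$. Then $\delta(S)=\delta_1+\delta_2$. If some $S_i$ is empty, (\ref{eqn:sparse}) is inherited from the other drawing, so we assume that neither is. By (\ref{eqn:half}), $\delta_1=0$ implies $u_2,u_3\in\Delta$. Since $u_a$ and $u_b$ are close to $u$, $\delta_2=0$ likewise implies $u_1,u_4\in\Delta$. Hence $\delta(S)=0$ only if $f(\Delta)=0$. This proves (\ref{eqn:sparse}) when $|\Delta|\ge2$.

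Let $|\Delta|=1$. Then $\delta_1\ge1$, and we are done unless $\delta_2=0$. In that case $u_1=u_4=u$ and $\Delta=\{u\}$. As $\Delta_2$ has three elements, $a,b\in S$. Then $|S_1|\ge2$ and $\Delta_1=\{u\}$, so $\delta_1\ge2$.

Let $\Delta$ be empty. Then $\delta_1,\delta_2\ge1$, and we need one of them to be at least 2. If $S$ contains both $a$ and $b$, or neither, then $\delta_1\ge2$. If it contains exactly one, then $|\Delta_1|=|\Delta_2|=1$ and some $S_i$ has at least two sticks, so $\delta_i\ge2$.
\end{proof}

We now straighten basic tangles. The crossing information plays no role here.

\begin{proposition}\label{prop:stretch}
Let $B$ be a basic tangle and $\mathbf u$ a frame. There is an orientation preserving homeomorphism from the interior of the disk of $B$ to the plane with the following properties.
\begin{enumerate}
\item The end $i$ becomes a ray of direction $u_i$, and the other edges become segments.
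\item At each crossing, one pair of opposite edges makes a straight angle.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n=c(B)$. The graph $G(B)$ has no multiple edges. Otherwise two crossings, or all crossings but one, would form a set $W$ with $|\partial W|\le4$. In particular the crossings $w_1,\ldots,w_4$ incident to the four ends are distinct. After a cyclic renumbering we have $\theta_3+\theta_4<\pi$. Then $u_1,u_2,u_3$ satisfy a linear relation with positive coefficients, and $u_4$ lies in the closed cone spanned by $u_3$ and $u_1$.

\subsection*{Step 1} We choose the edges which are to make straight angles. Give $G(B)$, including $v_0$, alternating crossing information so that the ends 1 and 3 pass under at $w_1$ and $w_3$, and the ends 2 and 4 pass over at $w_2$ and $w_4$. At each crossing other than $w_2$, call the two edges of the understrand \emph{straight}. At $w_2$, call the two edges of the overstrand straight. These are the end 2 and an edge $w_2w'$, which is straight at $w'$ too. The edges which are not straight at a crossing are its \emph{legs}. Thus the ends $1,2,3$ are straight and the end 4 is a leg.

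An \emph{exit\/} of a set $W$ of crossings is an edge of $\partial W$ which is straight at its endpoint in $W$. We claim the following.
\begin{itemize}
\item[$(*)$] If a nonempty connected set $W$ of crossings has at most two exits, then it is a single crossing or $\{w_2,w'\}$. These sets have exactly two exits, which are not both ends.
\end{itemize}
The set of all crossings has three exits, so let $2\le|W|<n$. Every edge passes under at exactly one endpoint, and $W$ spans $2|W|-\frac12|\partial W|$ edges. Hence $\frac12|\partial W|\ge3$ edges of $\partial W$ pass under at their endpoint in $W$. If $w_2\notin W$, these are the exits. If $w_2\in W$, we gain the end 2 and lose at most two edges. There is a net loss, of one exit, only if $w'$ is the only neighbor of $w_2$ in $W$. Then $|\partial W|=|\partial(W\setminus\{w_2\})|+2$, which is at least 8 unless $W=\{w_2,w'\}$. This proves the first assertion.

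A single crossing is incident to at most one end. If both exits of $\{w_2,w'\}$ were ends, they would be the end 2 and one of the ends 1 and 3. One side of the triangle $v_0w_2w'$ would then be entered by just two half edges, one at $w_2$ and one at $w'$. This contradicts primeness or the absence of multiple edges, and $(*)$ is proved.

\subsection*{Step 2} We delete the end 4 and look for positions $p(v)\in\mathbb R^2$ of the crossings and for numbers $\lambda_1,\lambda_2,\lambda_3>0$. The \emph{vector\/} of an edge $vv'$ at $v$ is $p(v')-p(v)$, and the vector of the end $i$ at $w_i$ is $\lambda_iu_i$. We require that at every crossing the vectors of the two straight edges have sum zero.

Consider the random walk which at each crossing chooses a straight edge with probability $\frac12$ and moves along it, or stays if that edge is an end. If $Q$ is its transition matrix, our requirement reads
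$$2(I-Q)p=\sum_{i=1}^3\lambda_iu_i\mathbf 1_{w_i}.$$
A recurrent class is connected and all its exits are ends. By $(*)$ it contains $w_1,w_2,w_3$. So there is only one recurrent class, and the left kernel of $I-Q$ is spanned by a vector $\rho$ with $\rho(w_i)>0$ for $i=1,2,3$. We choose the $\lambda_i>0$ so that $\sum\rho(w_i)\lambda_iu_i=0$. Then a solution $p$ exists.

\subsection*{Step 3} We show that no crossing degenerates. Let the three ends terminate at new vertices $q_1,q_2,q_3$, and join these by a triangle around the tangle. This gives a plane graph. Let $\varphi$ be a nonzero linear function on $\mathbb R^2$. Put $h(v)=\varphi(p(v))$ for a crossing $v$, and let $h(q_i)$ be $+\infty$, $-\infty$ or $h(w_i)$ according as $\varphi(u_i)$ is positive, negative or zero. Both infinite values occur.

For every real $t$, the set $U^+$ of vertices with $h>t$ is connected. To see this, suppose that a component of $U^+$ has no vertex of value $+\infty$. Then it contains no $q_i$. At a crossing where $h$ is largest in this component, $\varphi$ is nonpositive on both straight vectors, and hence zero on both. The walk cannot leave the set of such crossings, so this set contains $w_1,w_2,w_3$. Then $\varphi(u_i)=0$ for $i=1,2,3$, which is impossible. As the vertices of value $+\infty$ are mutually adjacent, $U^+$ is connected. So is the set $U^-$ of vertices with $h<t$, and an edge of the triangle joins $U^+$ to $U^-$.

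Call a crossing \emph{flat\/} if $\varphi$ vanishes on its straight vectors. Let $v$ be flat, put $t=h(v)$, and let $W$ be the component containing $v$ of the set of flat crossings of value $t$. An edge is \emph{level\/} if both endpoints have value $t$. A level edge of $\partial W$ leads to a non-flat crossing or to some $q_i$. In both cases it leads to a vertex adjacent to both $U^+$ and $U^-$.

Two level edges of $\partial W$ cannot lead to the same vertex $y$. Otherwise they are the legs of the crossing $y$, and a cycle through $y$ and $W$ separates the two straight neighbors of $y$, although these lie in the connected set $U^+\cup U^-$. Three level edges of $\partial W$ would therefore give three vertices, each adjacent to $W$, $U^+$ and $U^-$. This is a $K_{3,3}$ minor in a plane graph. So $\partial W$ has at most two level edges.

Every exit of $W$ is level. By $(*)$, $W$ is $\{v\}$ or $\{w_2,w'\}$, and its two exits are the only level edges of $\partial W$. Hence no leg of $v$ is level. Suppose that $v$ has two legs and both lead to $U^+$. Then a cycle through $v$ and $U^+$ separates the far endpoints of the two exits. This is impossible, as both are adjacent to $U^-$. The same holds with $U^+$ and $U^-$ exchanged.

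We have shown that if $\varphi$ vanishes on the straight vectors at a crossing, then it is nonzero on the leg vectors, with opposite signs if there are two. The straight vectors are nonzero, since otherwise we could take $\varphi$ to vanish on a leg vector. So they span a line, the leg vectors are transverse to it, and two legs point to opposite sides of it.

\subsection*{Step 4} We draw the edges as segments and the three ends as rays, and show that this is an embedding. The crossings span a connected graph, by primeness. So $B$ without the end 4 has $n-1$ inner regions and three outer regions, with $4n-1$ corners in all. At each corner we measure the angle in $(0,\pi]$ between the two edge vectors. By Step~3, the angles at each crossing have sum $2\pi$, and only one angle equals $\pi$, namely the one at $w_4$ from which the end 4 was deleted. Hence the total curvatures of the images of the boundaries of the regions add up to
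$$(4n-1)\pi-2n\pi=(2n-1)\pi.$$

A closed polygon has total curvature at least $2\pi$. If equality holds and no angle is zero, it is the boundary of a convex polygon, traversed once~\cite{Mi1950}. The boundary of an outer region comes in with a direction $-u_i$ and leaves with a direction $u_j$. Its total curvature is at least the angle between these two vectors, which is less than $\pi$. In the case of equality it always turns the same way and bounds a convex set. These three angles have sum $3\pi-2\pi=\pi$. All the lower bounds together add up to $2(n-1)\pi+\pi$, so each of them is attained.

We can therefore extend our map by a homeomorphism from each region onto a convex set. At a crossing other than $w_4$, the four convex sets fill the four sectors between the edges. Every edge is incident to such a crossing, so the two convex sets along any edge lie on opposite sides of it. It follows that the map is a local homeomorphism everywhere, including at $w_4$. It is proper, so it is a covering of the plane and hence a homeomorphism. It preserves orientation because $u_1,u_2,u_3$ are in counterclockwise order.

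It remains to restore the end 4. The point $p(w_4)$ is interior to a side of the convex region between the rays 3 and 1. The boundary of this region turns at $p(w_3)$ and at $p(w_1)$, so both $u_3$ and $u_1$ point strictly inwards from that side. Both are directions of rays contained in the region. Hence the ray from $p(w_4)$ with direction $u_4$ runs in the interior of the region, and we take it as the end 4.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
The following proposition reverses the contractions of Lemma~\ref{lem:contract}. The right side of a tangle $T$ is called \emph{free\/} if its two ends belong to different strings and $T$ is not a row. Another side is free if it becomes a free right side after a rotation.

\begin{proposition}\label{prop:main tool}
Let $T$ be a prime tangle with $c(T)\ge2$, and let $\mathbf u$ be a frame such that $\theta_i>0$ unless side $i$ is free. Then $T$ has a sparse drawing with frame $\mathbf u$ and at most $c(T)+m(T)$ joints.
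\end{proposition}

\begin{proof}
We use induction on $c(T)$. We may rotate $T$ and renumber the frame accordingly. By Lemma~\ref{lem:contract}, one of the following occurs, where all summands are prime.
\begin{itemize}
\item \textit{Case I.} $T=X+X$.
\item \textit{Case II.} $T=T_1+X$ or $T=X+T_1$, with $c(T_1)\ge2$.
\item \textit{Case III.} $T=T_1+T_2$, where neither summand is a row. In particular both have at least two crossings.
\item \textit{Case IV.} $T$ is obtained from a basic tangle $B$ by replacing each crossing $v$ with a prime tangle $T_v$.
\end{itemize}
Indeed, if a summand is a row, we can split off its outermost crossing instead.

\subsection*{Case I} No side is free, so all $\theta_i$ are positive. Choose $u$ strictly between $u_1$ and $u_2$ with $-u$ strictly between $u_3$ and $u_4$. Draw the rays 1 and 2 from the point $-u$ and the rays 3 and 4 from the point $u$. The ray 1 crosses the ray 4, the ray 2 crosses the ray 3, and there are no other crossings. There are two joints. Every set of two or three sticks has $\delta\ge1\ge f$, and the set of all four has $\delta=f=0$.

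\subsection*{Case II} After a half turn if necessary, $\theta_3+\theta_4<\pi$. A flype moves the single crossing from one side of $T_1$ to the other and turns $T_1$ over. It gives an equivalent prime tangle with the same number of crossings and the same free sides. So we may also assume that $T=T_1+X$.

If $\theta_4>0$, we apply the induction hypothesis to $T_1$ with the frame $\mathbf u'$ and then use Lemma~\ref{lem:bend}(1). If $\theta_4=0$, the right side of $T$ is free, and hence so is the right side of $T_1$. We apply the induction hypothesis to $T_1$ with the frame $\mathbf u$ and then use Lemma~\ref{lem:bend}(3).

\subsection*{Case III} After a half turn if necessary, $\theta_2>0$. If $\theta_4=0$, the right side of $T$ is free. Then the strings of both $T_1$ and $T_2$ run from left to right, so their right sides are free. The induction hypothesis and Lemma~\ref{lem:sum} give the required drawing.

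Let $\theta_4>0$. The same argument applies if the right side of $T_1$ is free, or, after a half turn, if the left side of $T_2$ is free. If neither is free, a string of $T_1$ and a string of $T_2$ form a closed component, so $m(T)=m(T_1)+m(T_2)+1$. By the induction hypothesis and Lemma~\ref{lem:bend}(2), we can use Lemma~\ref{lem:sum} with $n_1=c(T_1)+m(T_1)+1$ and $n_2=c(T_2)+m(T_2)$.

\subsection*{Case IV} We place $B$ in the plane as in Proposition~\ref{prop:stretch}. Call a crossing $v$ of $B$ \emph{plain\/} if $T_v$ is a single crossing. At each plain crossing, merge two edges which make a straight angle, and detach them from the point $v$. Then $B$ becomes a system of segments and rays whose endpoints are the crossings of $B$. No full line arises, because $\mathbf u$ has no opposite vectors. Move the endpoints slightly, keeping the directions of the rays, so that no three of them are collinear and no two lie on a line parallel to some $u_i$.

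Near a plain crossing $v$ we now see a line $\ell_v$ and two rays from one joint, exactly one of which crosses $\ell_v$. We call this local picture $P_v$ and give it the crossing information of $T_v$. At any other crossing $v$, the four directions form a frame with positive angles. By induction, $T_v$ has a sparse drawing $P_v$ with this frame and at most $c(T_v)+m(T_v)$ joints. Put a small copy of $P_v$ at $v$, and let each of the four sticks at $v$ end instead at the initial joint of the corresponding ray of $P_v$, taking the place of that ray. The four outer rays keep their directions. As the copies shrink, the directions of the sticks tend to those of the rays which they replace. So for sufficiently small copies we obtain a drawing of $T$ with frame $\mathbf u$, whose joints and crossings are those of the $P_v$. It has at most $c(T)+m(T)$ joints.

Let $S$ be a set of at least two sticks, and write $f=f(\Delta(S))$. Let $S_v$ be the corresponding set of sticks of $P_v$ and put $\delta_v=\delta(S_v)$. Then $\delta(S)=\sum_v\delta_v$ and all $\delta_v\ge0$. In the unperturbed picture of $B$, let $\Gamma$ be the union of the crossings with $S_v\ne\emptyset$ and the edges which are followed by sticks of $S$. Let $H$ be the closed convex hull of $\Gamma$. It is a polyhedron whose cone of unbounded directions is generated by $\Delta(S)$.

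An extreme point of $H$ is a crossing $v$ at which the edges of $\Gamma$ point into an open half plane. This remains true after our small perturbation. Therefore $\delta_v\ge1$, by (\ref{eqn:half}) if $v$ is not plain, and because $\ell_v\notin S_v$ if $v$ is plain. So (\ref{eqn:sparse}) holds whenever $H$ has at least $f$ extreme points. This is the case if $f=1$, since $H$ then contains no line. It is also the case if $f\ge2$ and $H$ is two-dimensional. If $H$ is a point $v$, then $v$ is not plain and $S=S_v$ contains no ray of $P_v$, so $\delta(S)\ge3$.

It remains to consider a segment $H$ with $f=3$ and a ray $H$ with $f=2$. Here $H$ has $f-1$ extreme points. If (\ref{eqn:sparse}) fails, then $\delta_v=1$ at these points and $\delta_v=0$ elsewhere. At an extreme point, $S_v$ contains at most one ray of $P_v$, so $\delta_v=1$ forces it to consist of a single ray. At any other crossing of $\Gamma$ there are at most two edges of $\Gamma$, so $\delta_v=0$ forces $v$ to be plain and $S_v=\{\ell_v\}$. Then $S$ is a single stick, contrary to our assumption.
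\end{proof}

A \emph{long polygonal link\/} is a disjoint union in $\mathbb R^3$ of closed polygons and one polygonal line which begins and ends with rays of linearly independent directions. With the point at infinity it forms a link in $S^3$.

\begin{lemma}\label{lem:long}
Let $D$ be a prime diagram of a link $L$ with $c(D)$ crossings, and let $K$ be a component of $L$. Then $L$ is represented by a long polygonal link with at most $c(D)+\mu(L)$ joints whose unbounded component is $K$.
\end{lemma}

\begin{proof}
If $c(D)=2$, then $L$ is a Hopf link or a 2-component unlink. A triangle and two rays from a common joint suffice.

Let $c(D)\ge3$. Choose a crossing $v_0$ on $K$. The part of $D$ outside a small disk around $v_0$ in the sphere is a prime tangle $T$ with $c(T)=c(D)-1$ and $m(T)\le\mu(L)-1$. We number its ends so that the ends 1 and 3 belong to $K$. Take the frame with arguments $0^\circ$, $60^\circ$, $170^\circ$, $300^\circ$ and a drawing of $T$ given by Proposition~\ref{prop:main tool}. Cut the rays 2 and 4 at equally distant points far away, and join these points by a segment $g$. It crosses the ray 1 and nothing else, and this crossing restores $v_0$. We obtain a figure for $L$ with two rays and at most $c(T)+m(T)+2\le c(D)+\mu(L)$ joints.

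We check the hypothesis of Lemma~\ref{lem:lift}. Let $|S|\ge2$, and regard $S_0=S\setminus\{g\}$ as a set of sticks of the drawing of $T$. If $g\notin S$, then
$$\delta(S)+k(S)=\delta(S_0)+k(S_0)\ge f(\Delta(S_0))+|\Delta(S_0)|\ge3.$$
If $g\in S$, the two new joints are counted, and the new crossing is counted exactly when $S$ contains the ray 1. Hence $\delta(S)+k(S)$ equals $\delta(S_0)+3$ if $S$ contains the ray 3, and $\delta(S_0)+2$ if it does not. In the latter case $\Delta(S_0)\subset\{u_4,u_1,u_2\}$ lies in an open half plane. By (\ref{eqn:half}), the value is at least 3 in both cases. Lemma~\ref{lem:lift} now gives the long polygonal link.
\end{proof}

We finish by proving that every connected diagram $D$ of a link $L$ satisfies
$$s(L)\le c(D)+\mu(L)+2.$$
We use induction on $c(D)$. If $c(D)=0$, then $L$ is represented by a triangle. If $D$ has a loop edge, we remove it by a Reidemeister move. So we assume that $D$ has crossings and no loop edge.

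We claim that $D$ is a connected sum of a connected diagram $D_1$ and a prime diagram $D_2$. If $D$ is prime, let $D_1$ be a circle. Otherwise choose a minimal nonempty set $W$ of crossings with $|\partial W|=2$. Both $W$ and its complement are connected, so a simple closed curve meeting $D$ in two points separates them. Let $D_2$ be the diagram obtained by closing up the side of $W$, and let $D_1$ be obtained from the other side. As $D$ has no loop edge, $|W|\ge2$. A cut of $D_2$ by two edges would have a side which does not contain both endpoints of the closing edge, and this side would contradict the minimality of $W$. Hence $D_2$ is prime.

Thus $L$ is a connected sum of the links $L_1$ and $L_2$ of these diagrams, along components $K_1$ and $K_2$. For knots, the step which follows is the inequality $s(K_1\sharp K_2)\le s(K_1)+s(K_2)-3$ of~\cite{ABGW1997}. In general, take a polygonal link for $L_1$ with $s(L_1)$ joints. Choose a joint $y$ of $K_1$ which is not collinear with its neighbors $y'$ and $y''$. Take a long polygonal link for $L_2$ with unbounded component $K_2$, as in Lemma~\ref{lem:long}. An orientation preserving linear map sends the directions of its rays to $y'-y$ and $y''-y$, in the order required by the orientations of $K_1$ and $K_2$. Place a very small copy of the image at $y$. Replace its two rays and the two sticks at $y$ by the segments from the initial joints of the rays to $y'$ and $y''$. This is a polygonal link for $L$ in which $y$ is no longer a joint. By the induction hypothesis,
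$$s(L)\le\bigl(c(D_1)+\mu(L_1)+2\bigr)-1+\bigl(c(D_2)+\mu(L_2)\bigr)=c(D)+\mu(L)+2,$$
since $\mu(L)=\mu(L_1)+\mu(L_2)-1$. A minimal crossing diagram of a non-split link is connected, and Theorem~\ref{thm:main} follows.

\end{document}
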